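# Exceptional minimal sets for foliations by curves on $\mathbb P^n$, $n\ge 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct a holomorphic foliation by curves on $\mathbb P^n$ that has leaves accumulating on no singular point. These leaves fill a compact real-analytic threefold. For $n\ge 6$ the singular set can be taken finite. In high dimension, examples exist in every degree $d\ge2$.

## 1. Introduction

A foliation by curves $\mathcal F$ of degree $d$ on $\mathbb P^n=\mathbb{CP}^n$ is given by a homogeneous polynomial vector field $Y$ of degree $d$ on $\mathbb C^{n+1}$. Its singular set $\operatorname{Sing}\mathcal F=\{[q]: Y(q)\in\mathbb Cq\}$ is required to have codimension at least 2.

An *exceptional minimal set* is a nonempty compact union of leaves that is disjoint from $\operatorname{Sing}\mathcal F$ and minimal for these properties. By Zorn's lemma, one exists exactly when some leaf accumulates on no singular point. It is never a compact leaf, because the normal bundle of such a leaf would be both flat and ample.

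The exceptional minimal set problem of Camacho, Lins Neto and Sad [CLS] asks whether foliations on projective spaces can have such sets. Its best known case is the plane [DS, Problem 5.1]. That case extends to $\mathbb P^n$ in two ways: to foliations of codimension one, and to foliations by curves, that is, to polynomial differential equations.

### Previous results

* On $\mathbb P^2$ there is at most one exceptional minimal set [CLS], and it must carry hyperbolic holonomy [BLM]. Corrêa and Reis [CR] recently excluded such sets for all Jouanolou foliations of degree at least two.
* In codimension one, on $\mathbb P^n$ with $n\ge3$, there are none (Lins Neto [LN]). Adachi and Brinkschulte [AB], proving a conjecture of Brunella [Bru], extended this to all compact manifolds of dimension at least 3 when the normal bundle is ample. Partial nonexistence results in higher codimension are in [CF, Bri].
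* For foliations by curves on $\mathbb P^n$, Loray and Rebelo [LR] found open sets of foliations with all leaves dense, for all $n,d\ge2$.
* Ghys observed that suspensions of Fuchsian groups give compact laminations embedded in $\mathbb P^3$ ([Gh], see [FS, §2.1]). That construction does not provide a foliation of the ambient space.

To my knowledge, no foliation of any projective space was known to have an exceptional minimal set.

### New results

Call $\mathcal F$ *exceptional* if there is a nonempty compact real-analytic submanifold $M\subset\mathbb P^n\setminus\operatorname{Sing}\mathcal F$, of real dimension 3, that is a union of leaves. Such an $M$ contains an exceptional minimal set.

**Theorem A.** *For every $n\ge4$ there is an exceptional foliation by curves on $\mathbb P^n$. Its degree can be taken to be $50$ if $n=4$, and any $d\ge50$ if $n\ge5$.*

**Theorem B.** *For every $n\ge6$ there is an exceptional foliation by curves on $\mathbb P^n$ with finite singular set. Its degree can be taken to be $103$ if $n=6$, and any $d\ge103$ if $n\ge7$.*

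**Theorem C.** *Let $d\ge2$. For all sufficiently large $n$ there is an exceptional foliation by curves of degree $d$ on $\mathbb P^n$ with finite singular set. No foliation by curves of degree $0$ or $1$ has an exceptional minimal set.*

Theorem A settles the problem for foliations by curves in all dimensions $n\ge4$. The answer is the opposite of the one in codimension one. The cases $n=2$ and $n=3$ are **not** settled here.

### Method

We start from the idea of Déserti and Cerveau [DC]. They view a foliation as the orbits of a Lie algebra of vector fields on the cone, containing the radial field, and they compute with invariants. On $\mathbb P^n$ they use linear fields, but their introduction also mentions the triangular group acting on a quotient of $\mathrm{SL}_2(\mathbb C)$. We take this action on a domain in $\Gamma\backslash \mathrm{PSL}_2(\mathbb C)$, with $\Gamma$ cocompact Fuchsian. It has an evident invariant real hypersurface.

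We then look for $\Gamma$-invariant coordinates in which one generator is a weighted radial field and the other, $D$, is polynomial. The natural candidates are quasimodular forms. For cocompact $\Gamma$, however, they form a ring that is not finitely generated [OA]. Clearing denominators does not help, because it creates zeros on the invariant hypersurface.

Instead we extract roots of two automorphic forms and multiply $D$ by the Jacobian of the resulting cover. This creates no zeros, and we show that a ring with five generators is stable under the new field. A generic finite map then takes us from weighted to ordinary projective space.

The $\mathfrak{sl}_2$ calculus of §2 is that of Rankin–Cohen brackets and quasimodular forms [Za, OA]. It is related to Halphen's equations [Gu]. Pulling back laminations by maps in general position appears, for surfaces, in [FS, §2.1].

## 2. The homogeneous model

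Let $\mathbb H$ be the upper half-plane and let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ be discrete and cocompact. Put
$$\Omega=\{g\in\mathrm{PSL}_2(\mathbb C): g(0)\in\mathbb H\}.$$
Writing $g(t)=\tau+\lambda t/(1-\varepsilon t/2)$ identifies $\Omega$ with $\mathbb H\times\mathbb C^*\times\mathbb C$. The group $\Gamma$ acts on the left, freely and properly discontinuously, by
$$\gamma(\tau,\lambda,\varepsilon)=\bigl(\gamma(\tau),\ \gamma'(\tau)\lambda,\ \varepsilon+\lambda\gamma''(\tau)/\gamma'(\tau)\bigr).$$
It preserves the left-invariant vector fields
$$D=\lambda\partial_\tau+\varepsilon\lambda\partial_\lambda+\tfrac12\varepsilon^2\partial_\varepsilon,\qquad W=\lambda\partial_\lambda+\varepsilon\partial_\varepsilon,\qquad \delta=\partial_\varepsilon ,$$
which satisfy $[W,D]=D$ and $[\delta,D]=W$.

The map $\varphi=g(\infty)=\tau-2\lambda/\varepsilon$ from $\Omega$ to $\mathbb P^1$ is a $\Gamma$-equivariant first integral of $D$ and $W$. For fixed $(\tau,\lambda)$ it is a Möbius function of $\varepsilon$. Hence
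$$N=\varphi^{-1}(\mathbb{RP}^1)$$
is a closed real-analytic hypersurface, invariant under $\Gamma$ and under the complex flows of $D$ and $W$. On $N$ we have
$$|\varepsilon|\le 2|\lambda|/\operatorname{Im}\tau. \tag{1}$$

A $\Gamma$-invariant holomorphic function $G$ on $\Omega$ has *degree* $m$ if $WG=mG$. In that case $DG$ has degree $m+1$, and
$$\delta DG=D\delta G+mG. \tag{2}$$
We call $G$ a *form* if moreover $\delta G=0$. The forms $G_0(\tau)\lambda^m$ correspond to the $\Gamma$-invariant holomorphic differentials $G_0(\tau)(d\tau)^m$.

Given forms $P,Q$ of positive degrees $a,b$, put
$$u=DP/a,\qquad v=DQ/b,\qquad z=Pv-Qu.$$
By (2), $\delta u=P$ and $\delta v=Q$. So $z$ is a form, of degree $c=a+b+1$. Call $(\Gamma,P,Q)$ *admissible* if $|a-b|\ne1$ and the following hold.

* **(H1)** $P,Q,z$ generate the algebra of forms, and $z^2=f(P,Q)$ for a polynomial $f$.
* **(H2)** As a function of $\tau$, the product $PQz$ has only simple zeros.
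* **(H3)** $(P,Q,z)$ induces a bijection from $\Gamma\backslash(\mathbb H\times\mathbb C^*)$ onto $\{z^2=f(P,Q)\}\setminus\{0\}\subset\mathbb C^3$.

**Example 1** ($a=b=1$). Let $\Gamma\backslash\mathbb H$ be the genus two curve $s^2=t^6+1$, with $\Gamma$ torsion-free. Take $P=dt/s$ and $Q=t\,dt/s$. Then $z=(dt)^3/s^2$ and $z^2=P^6+Q^6$.

The forms $P,Q,z$ vanish simply, at the points over $t=\infty$, over $t=0$, and at the Weierstrass points respectively. This gives (H2). The ring $\mathbb C[P,Q]\oplus z\,\mathbb C[P,Q]$ has dimension $2$ in degree $1$ and $2m-1$ in degree $m\ge2$, so (H1) follows from Riemann–Roch. Finally, $(P,Q,z)$ encodes a point of the curve, through $t=Q/P$ and $s=z/P^3$, together with a nonzero tangent vector there. The chart at infinity is symmetric, so (H3) holds.

**Example 2** ($a=6$, $b=14$). Let $\Gamma$ be the $(2,3,7)$ triangle group. Let $t:\mathbb H\to\mathbb P^1$ be the quotient map, taking the values $1,0,\infty$ at the elliptic points of orders $2,3,7$. Put
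$$P=\frac{(dt)^6}{t^4(t-1)^3},\qquad Q=\frac{(dt)^{14}}{t^9(t-1)^7}.$$
Then $Q^3/P^7=t$, and therefore
$$z=\frac{PQ\,dt}{42\,t}=\frac{(dt)^{21}}{42\,t^{14}(t-1)^{10}},\qquad (42z)^2=Q^3-P^7 .$$
Counting orders shows that $P,Q,z$ are holomorphic. They vanish simply, exactly at the elliptic points of orders $7,3,2$ respectively. This gives (H2).

Every other $\Gamma$-orbit is the simple zero set of some $Q^3-t_0P^7$. So every nonzero form is a product of these forms and a form without zeros. The latter is constant, since $\Gamma\backslash\mathbb H$ is a compact hyperbolic orbifold. This gives (H1).

On both sides of the map in (H3), $\mathbb C^*$ acts transitively on each level set of $t=Q^3/P^7$. On both sides the stabilizers have orders $7,3,2$ over $t=\infty,0,1$, and are trivial elsewhere. The map is equivariant, so it is bijective.

Now fix an admissible triple and put
$$U=\frac{2Du}{2a+1},\qquad V=\frac{2Dv}{2b+1},\qquad \theta=\frac{Dz}{c}.$$
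By (2), $\delta U=2u$, $\delta V=2v$ and $\delta\theta=z$. By (H1), the ring $A_0=\mathbb C[P,Q,u,v]$ contains every form.

**Lemma 1.** *There are forms $F_1,\dots,F_6$ of positive degree such that*
$$\begin{aligned}
PU&=u^2+F_1, & QU&=uv-\theta+F_3, & P\theta&=zu+F_5,\\
QV&=v^2+F_2, & PV&=uv+\theta+F_4, & Q\theta&=zv+F_6 .
\end{aligned}\tag{3}$$
*Moreover, the following three functions belong to $A_0$:*
$$P\,DU-(a+1)uU,\qquad Q\,DV-(b+1)vV,\qquad D\theta-(c+\tfrac12)(uV-vU). \tag{4}$$

*Proof.* Define the $F_i$ by (3). Each is killed by $\delta$. For example, $\delta F_3=2Qu-(Pv+Qu)+z=0$.

We claim that if $G$ has degree $m+1$ and $\delta G$ is a form of degree $m\notin\{0,c\}$, then $G\in A_0$. Indeed, by (H1) we can write $\delta G=PF'+QF''$ with $F',F''$ forms. Then $G-uF'-vF''$ is a form, which proves the claim.

The degrees $2a+2$ and $2b+2$ of $F_1$ and $F_2$ differ from $c$, because $|a-b|\neq1$. So (2) and the claim give $DF_1,DF_2\in A_0$. Applying $D$ to the first column of (3) shows that $DF_1$ and $DF_2$ are the first two functions in (4).

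Finally, $\delta D\theta=(2c+1)\theta$ and $\delta(uV-vU)=PV-QU=2\theta+F_4-F_3$. Hence $\delta$ sends the third function in (4) to $(c+\frac12)(F_3-F_4)$. This is a form of degree $c+1$, so the claim applies. ∎

## 3. Extracting roots

For $k\ge2$ let
$$\Omega_k=\{(\tau,\lambda,\varepsilon,x,y)\in\Omega\times\mathbb C^2:\ x^k=P,\ y^k=Q\}.$$
By (H2), this is a smooth threefold on which $x$ and $y$ have no common zero. The group $\Gamma$ acts on it, fixing $x$ and $y$. The group $\mathbb C^*$ acts by
$$\mu\cdot(\tau,\lambda,\varepsilon,x,y)=(\tau,\mu^k\lambda,\mu^k\varepsilon,\mu^ax,\mu^by).$$
Let $\mathcal W$ be the generator of this action. The *weight* of a function is its $\mathcal W$-eigenvalue.

The holomorphic vector field
$$\mathcal D=k(xy)^{k-1}D+a\,y^{k-1}u\,\partial_x+b\,x^{k-1}v\,\partial_y \tag{5}$$
kills $x^k-P$ and $y^k-Q$, so it is tangent to $\Omega_k$. It is $\Gamma$-invariant and raises weights by
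$$K=k+(k-1)(a+b).$$

The fields $\mathcal D$ and $\mathcal W$ are linearly independent at every point of $\Omega_k$. To see this, note first that $\mathcal W\lambda\ne0$. Where $xy\neq0$, we have $\mathcal D\tau\ne0=\mathcal W\tau$. Where $x=0$, (H2) gives $y\ne0$ and $u\neq0$, so $\mathcal Dx\neq0=\mathcal Wx$. The case $y=0$ is symmetric.

**Definition.** A *weighted model* consists of positive integers $w_0,\dots,w_n$ and $K$, a vector field $X=\sum X_i\partial_{p_i}$ on $\mathbb C^{n+1}$, and a set $\Lambda\subset\mathbb C^{n+1}\setminus\{0\}$, with the following properties. Here $E=\sum w_ip_i\partial_{p_i}$.

1. Each $X_i$ is a weighted homogeneous polynomial of weight $w_i+K$.
2. $\Lambda$ is a nonempty closed real-analytic submanifold of $\mathbb C^{n+1}\setminus\{0\}$, of real dimension 5, invariant under the weighted action of $\mathbb C^*$.
3. At each $p\in\Lambda$, the vectors $X(p)$ and $E(p)$ are independent over $\mathbb C$, and $\mathbb CX(p)\subset T_p\Lambda$.

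**Lemma 2.** *Let $g_0,\dots,g_n$ be $\Gamma$-invariant holomorphic functions on $\Omega_k$ of positive weights $w_i$, the first four being $x,y,u,v$. Suppose that $\mathcal Dg_i=X_i(g_0,\dots,g_n)$ for weighted homogeneous polynomials $X_i$ of weights $w_i+K$. Let $\Psi=(g_0,\dots,g_n)$, and let $N_k\subset\Omega_k$ be the preimage of $N$.*

*Then $X$ and $\Lambda=\Psi(N_k)$ form a weighted model. Moreover, $X$ and $E$ are independent on all of $\Psi(\Omega_k)$.*

*Proof.* First, $\Psi$ is injective on $\Gamma\backslash\Omega_k$. The values of $x,y,u,v$ determine $P,Q,z$, hence $(\tau,\lambda)$ modulo $\Gamma$ by (H3). They then determine $\varepsilon$, because $\partial_\varepsilon(u,v)=(P,Q)$ is nonzero and independent of $\varepsilon$.

Next, $\Psi$ is an immersion. A tangent vector in $\ker d\Psi$ is killed by $dP$, $dQ$ and $dz$. We have $\partial(P,Q)/\partial(\tau,\lambda)=-abz/\lambda^2$, so where $z\ne0$ the vector is killed by $d\tau$ and $d\lambda$. Where $z=0$, (H2) shows that $dz$ is a nonzero multiple of $d\tau$ and that $\partial_\lambda P\ne0$, which gives the same conclusion. Then $du=dv=0$ forces $d\varepsilon=0$. Since also $dx=dy=0$, the vector is zero.

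The function $\varepsilon$ is everywhere part of a local coordinate system on $\Omega_k$, with $\tau$ and $\lambda$ depending only on the other coordinates. Hence $\varphi$ is a submersion on $\Omega_k$, and $N_k$ is a closed real-analytic hypersurface. It is tangent to $\mathbb C\mathcal D$, because $\mathcal D\varphi=0$.

By (1) and cocompactness, $\Gamma\backslash N_k$ is the $\mathbb C^*$-orbit of a compact set. The map $\Psi$ is equivariant, has positive weights, and omits the value $0$. So $\Psi:\Gamma\backslash N_k\to\mathbb C^{n+1}\setminus\{0\}$ is proper, and therefore a closed embedding. The remaining assertions follow from $d\Psi(\mathcal D)=X\circ\Psi$ and $d\Psi(\mathcal W)=E\circ\Psi$. ∎

## 4. From weighted to ordinary projective space

**Lemma 3.** *Given a weighted model, put $d=1+K+\sum_{i=0}^n(w_i-1)$.*

**(a)** *There is an exceptional foliation by curves of degree $d$ on $\mathbb P^n$.*

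**(b)** *Suppose that $\Lambda\subset Z$, where $Z$ is the common zero set of weighted homogeneous polynomials $G_j$ of weights at most $d$. Suppose also that*
$$\dim_{\mathbb C} Z\le3,\qquad \dim_{\mathbb C}\bigl(Z\cap\{X\wedge E=0\}\bigr)\le1 .$$
*Then the foliation can be chosen with finite singular set.*

*Proof.* Let $\mathcal V$ be the vector space of maps $\Phi=(\Phi_0,\dots,\Phi_n):\mathbb C^{n+1}\to\mathbb C^{n+1}$ in which $\Phi_i$ is an ordinary homogeneous polynomial of degree $w_i$. For $\Phi\in\mathcal V$ put
$$Y(q)=\operatorname{adj}(d\Phi_q)\,X(\Phi(q)),$$
where $\operatorname{adj}$ denotes the adjugate matrix. This field is homogeneous of degree $d$. With $p=\Phi(q)$,
$$d\Phi_q(Y(q))=\det(d\Phi_q)\,X(p),\qquad d\Phi_q(q)=E(p). \tag{6}$$

*Good points are nonsingular.* Call $q\neq0$ *good* if $X(p)$ and $E(p)$ are independent and
$$\operatorname{Im}d\Phi_q+\mathbb CX(p)=\mathbb C^{n+1}. \tag{7}$$
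We claim that $Y(q)\notin\mathbb Cq$ at a good point. If $d\Phi_q$ is invertible, this follows from (6). Otherwise $d\Phi_q$ has rank $n$, and $X(p)$ is not in its image. The adjugate then has kernel $\operatorname{Im}d\Phi_q$ and image $\ker d\Phi_q$. So $Y(q)$ is a nonzero vector of $\ker d\Phi_q$, while $q\notin\ker d\Phi_q$ by (6).

*General position.* Work in one of the $n+1$ standard charts, say $q=(1,\zeta)$ with $\zeta\in\mathbb C^n$. Consider the map
$$\mathcal V\times\mathbb C^n\to J=\mathbb C^{n+1}\times\operatorname{Hom}(\mathbb C^n,\mathbb C^{n+1}),\qquad(\Phi,\zeta)\mapsto(p,B)=\bigl(\Phi(1,\zeta),\ \partial_\zeta\Phi(1,\zeta)\bigr).$$
For fixed $\zeta$ it is linear and surjective, since all $w_i\ge1$. Hence it is a submersion. Pulling back a subset $\Sigma\subset J$ and projecting to $\mathcal V$ gives two facts.

* If $\Sigma$ is a finite union of real submanifolds of real codimension greater than $2n$, then for almost every $\Phi$ no $\zeta$ is sent into $\Sigma$.
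* If $\Sigma$ is constructible of complex codimension at least $n$, then for almost every $\Phi$ only finitely many $\zeta$ are sent into $\Sigma$.

By (6), $\operatorname{Im}d\Phi_q=\operatorname{Im}B+\mathbb CE(p)$. Suppose that $X(p)$ and $E(p)$ are independent. Then (7) fails exactly when the map
$$\mathbb C^n\xrightarrow{\ B\ }\mathbb C^{n+1}/\langle X(p),E(p)\rangle\simeq\mathbb C^{n-1}$$
is not onto. These $B$ form finitely many rank strata, each of complex codimension at least 2.

Consequently the pairs $(p,B)$ with $p\in\Lambda$ that violate (7) have real codimension at least
$$(2n+2-5)+4=2n+1 .$$
The pairs with $p=0$ have real codimension $2n+2$. So for almost every $\Phi$ we have $\Phi^{-1}(0)=\{0\}$, and every point of $\widehat M=\Phi^{-1}(\Lambda)$ is good.

*Proof of (a).* Such a $\Phi$ is proper, hence finite and surjective, so $\widehat M\neq\emptyset$. Since $\mathbb CX\subset T\Lambda$, (7) shows that $\Phi$ is transverse to $\Lambda$. Thus $\widehat M$ is a closed real-analytic submanifold of $\mathbb C^{n+1}\setminus\{0\}$, of dimension 5, invariant under scalars. By (6), its tangent spaces contain $\mathbb CY$.

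It follows that $M=\widehat M/\mathbb C^*$ is a compact real-analytic threefold that is a union of leaves and contains no singular point.

The singular set contains no hypersurface. Otherwise $M$ would lie in an affine variety, embedded in some $\mathbb C^r$. The squared norm would then attain its maximum on $M$ at an interior point of a holomorphic disc in a leaf, which is impossible. So $Y$ defines a foliation of degree exactly $d$.

*Proof of (b).* The pairs $(p,B)$ with $p\in Z$ that do not correspond to good points have complex codimension at least
$$\min\{(n+1-3)+2,\ (n+1)-1\}=n .$$
So we may also assume that $Y$ has only finitely many singular points on the projective variety $S$ defined by the $G_j\circ\Phi$. Note that $M\subset S$.

Replace $Y$ by $Y'=Y+\sum_j(G_j\circ\Phi)Y_j$, where $Y_j$ is a homogeneous vector field of degree $d-\operatorname{wt}G_j$. This changes nothing over $S$. For $[q]\notin S$, the affine map $(Y_j)_j\mapsto Y'(q)$ is onto $\mathbb C^{n+1}$, so the condition $Y'(q)\in\mathbb Cq$ has codimension $n$. For generic $Y_j$ it therefore holds at only finitely many points of $\mathbb P^n\setminus S$. ∎

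**Adding variables.** To a weighted model we may add a coordinate $p_{n+1}$ of any weight $w\ge1$, taking $X_{n+1}=0$ and replacing $\Lambda$ by $\Lambda\times\{0\}$. This increases $n$ by $1$ and $d$ by $w-1$. The hypotheses of (b) are preserved: add the equation $p_{n+1}=0$, whose weight is at most the new $d$. It therefore suffices to prove Theorem A for $(n,d)=(4,50)$ and Theorem B for $(n,d)=(6,103)$.

From now on let $A=\mathbb C[x,y,u,v]$, a ring of functions on $\Omega_k$ that contains $A_0$. We write $G\equiv G'$ when $G-G'\in A$. Such congruences may be added, and multiplied by elements of $A$.

## 5. Proof of Theorem A

Take Example 1 with $k=5$. Then $x,y$ have weight 1, $u,v$ have weight 10, $U,V$ have weight 15, and $K=13$. Lemma 1 gives
$$x^5U\equiv0,\qquad y^5V\equiv0,\qquad x^5V\equiv-y^5U, \tag{8}$$
$$x^5DU\equiv2uU,\qquad y^5DV\equiv2vV. \tag{9}$$
Define a function of weight 19 by
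$$h=(11x^4+14xy^3)\,U-(11y^4+14x^3y)\,V .$$

**Proposition 4.** *The ring $\mathbb C[x,y,u,v,h]$ is stable under $\mathcal D$. More precisely, $\mathcal Dx=y^4u$, $\mathcal Dy=x^4v$, and*
$$\mathcal Du\equiv\tfrac52\,y(x^3-y^3)h,\qquad \mathcal Dv\equiv\tfrac52\,x(x^3-y^3)h,\qquad \mathcal Dh\equiv11\,xy(xu+yv)h .$$

*Proof.* The formulas for $\mathcal Dx$ and $\mathcal Dy$ are part of (5). The rules (8) and (9) are symmetric under the exchange $(x,u,U)\leftrightarrow(y,v,V)$, which sends $h$ to $-h$.

By (8),
$$y^4h\equiv(11x^4y^4+14xy^7)U,$$
$$x^3y\,h\equiv14x^4y^4U-14x^6y^2V\equiv(14x^4y^4+14xy^7)U .$$
Subtracting gives $y(x^3-y^3)h\equiv3x^4y^4U$. By symmetry, $x(x^3-y^3)h\equiv3x^4y^4V$. Since $\mathcal Du=\frac{15}2x^4y^4U$ and $\mathcal Dv=\frac{15}2x^4y^4V$, the formulas for $\mathcal Du$ and $\mathcal Dv$ follow.

For $i\ge1$ and $j\ge0$, (8) and (9) give
$$\begin{aligned}\mathcal D(x^iy^jU)&=i\,x^{i-1}y^{j+4}uU+j\,x^{i+4}y^{j-1}vU+5x^{i+4}y^{j+4}DU\\&\equiv(i+10)\,x^{i-1}y^{j+4}uU .\end{aligned}$$
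Apply this with $(i,j)=(4,0)$ and $(i,j)=(1,3)$, and use the symmetric formula for $V$. The result is
$$\mathcal Dh\equiv154\,(x^3y^4+y^7)\,uU-154\,(x^4y^3+x^7)\,vV .$$
On the other hand, (8) gives
$$x^2y\,h\equiv14x^3y^4U-14x^5y^2V\equiv14(x^3y^4+y^7)U,$$
and by symmetry $xy^2h\equiv-14(x^4y^3+x^7)V$. Hence $\mathcal Dh\equiv11(x^2yu+xy^2v)h$. ∎

Taking homogeneous components, we can express the five derivatives as weighted homogeneous polynomials in $x,y,u,v,h$. Lemma 2 gives a weighted model with weights $(1,1,10,10,19)$ and $K=13$. Lemma 3(a) then gives an exceptional foliation on $\mathbb P^4$ of degree
$$1+13+(0+0+9+9+18)=50 .$$
This proves Theorem A. ∎

## 6. Proof of Theorem B

Take Example 2 with $k=2$, so that $(a,b,c)=(6,14,21)$, $P=x^2$ and $Q=y^2$. Put $h_1=xyU$ and $h_2=xyV$. From (5) and Lemma 1 we obtain
$$\mathcal Dx=6yu,\qquad\mathcal Dy=14xv,\qquad \mathcal Du=13h_1,\qquad \mathcal Dv=29h_2, \tag{10}$$
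and
$$\begin{aligned}
\mathcal D\theta&=2xy\,D\theta\equiv43(uh_2-vh_1),\\
\mathcal Dh_1&=(6Qu+14Pv)U+2PQ\,DU\equiv20\,uQU\equiv-20\,u\theta,\\
\mathcal Dh_2&=(6Qu+14Pv)V+2PQ\,DV\equiv44\,vPV\equiv44\,v\theta .
\end{aligned}$$
So Lemma 2 applies to $\Psi=(x,y,u,v,\theta,h_1,h_2)$. We choose the first four components of $X$ to be the polynomials in (10).

All seven weights are even, and so is $K=22$. Dividing them by 2 leaves the $\mathbb C^*$-orbits unchanged. We obtain a weighted model with weights
$$(3,7,7,15,22,18,26),\qquad K=11,\qquad d=1+11+91=103 .$$

It remains to check the hypotheses of Lemma 3(b). We now regard the seven symbols as coordinates on $\mathbb C^7$. Put $z=x^2v-y^2u$. Write each $F_i$ as a weighted homogeneous polynomial in $x^2,y^2,z$; it has no constant term. Put
$$\alpha=u^2+F_1,\qquad\beta=v^2+F_2,\qquad\alpha'=uv-\theta+F_3,\qquad\beta'=uv+\theta+F_4 .$$
By (3), these pull back under $\Psi$ to $PU$, $QV$, $QU$ and $PV$. So $\Psi(\Omega_2)$ lies in the set $Z$ defined by
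$$z^2=f(x^2,y^2),\qquad x^2\theta=zu+F_5,\qquad y^2\theta=zv+F_6, \tag{11}$$
$$xh_1=y\alpha,\qquad yh_1=x\alpha',\qquad xh_2=y\beta',\qquad yh_2=x\beta, \tag{12}$$
$$h_1^2=\alpha\alpha',\qquad h_2^2=\beta\beta',\qquad h_1h_2=\alpha\beta=\alpha'\beta' . \tag{13}$$
These equations have weights at most $52$, which is less than $d$.

*Points of $Z$ with $(x,y)\ne(0,0)$.* By (11) and (H3), the triple $(x^2,y^2,z)$ is the value of $(P,Q,z)$ at some $(\tau,\lambda)$. As $\varepsilon$ varies, the functions $(u,v)$ run through the whole line $Pv-Qu=z$. So some point of $\Psi(\Omega_2)$ has the given coordinates $x,y,u,v$. By (11) and (12), these coordinates determine $\theta,h_1,h_2$. This part of $Z$ is therefore equal to $\Psi(\Omega_2)$. It has dimension 3, and $X\wedge E\neq0$ on it by Lemma 2.

*Points of $Z$ with $x=y=0$.* Here $z$ and all the $F_i$ vanish. So (13) gives
$$\theta=0,\qquad h_1^2=u^3v,\qquad h_2^2=uv^3,\qquad h_1h_2=u^2v^2 .$$
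This part of $Z$ has dimension at most 2. On it $(vh_1-uh_2)^2=0$, so $vh_1=uh_2$. The coefficient of $\partial_u\wedge\partial_v$ in $X\wedge E$ is then
$$13h_1\cdot15v-29h_2\cdot7u=-8\,vh_1 .$$
Its square is $64u^3v^3$. Thus $X\wedge E=0$ forces $uv=0$, and hence $h_1=h_2=0$.

We conclude that $\dim Z=3$ and that $Z\cap\{X\wedge E=0\}$ lies in the union of the $u$-axis and the $v$-axis. Lemma 3(b) now proves Theorem B. ∎

## 7. Proof of Theorem C

Let $d\ge2$, and choose $m$ with $d_0=1+m(d-1)\ge103$. Theorem B gives an exceptional foliation of degree $d_0$ on $\mathbb P^7$ with finite singular set. Let $Y$ be a vector field defining it.

Let $n\ge\binom{m+7}{7}-1$. Let $\nu=(\nu_0,\dots,\nu_n)$ list all monomials of degree $m$ on $\mathbb C^8$, followed by zeros. Each $Y(\nu_i)$ is homogeneous of degree $m+d_0-1=md$. It therefore equals $\widehat Y_i(\nu)$ for some homogeneous polynomial $\widehat Y_i$ of degree $d$.

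The field $\widehat Y=(\widehat Y_i)$ is tangent to the Veronese variety $\nu(\mathbb P^7)\subset\mathbb P^n$. It induces the given foliation there, with the same singular points. This variety is cut out by equations of degree at most $2\le d$. So the last paragraph of the proof of Lemma 3 lets us make the singular set finite without changing $\widehat Y$ over $\nu(\mathbb P^7)$. The threefold $\nu(M)$ shows that the resulting foliation is exceptional.

In degree $0$, every leaf lies on a line through the singular point. In degree $1$, a leaf is an orbit $t\mapsto[e^{tL}q]$ of a matrix $L$. Decompose $q$ into generalized eigenvectors and let $t\to\infty$ along a generic real ray. The orbit converges to an eigendirection of $L$, which is a singular point. ∎
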